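\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\bS}{\mathbf S}
\newcommand{\bN}{\mathbf N}
\newcommand{\bE}{\mathbf E}
\newcommand{\bK}{\mathbf K}

\begin{document}

\title[Nc Wolff's theorem, restriction and local smoothing]{Noncommutative Wolff's maximal theorem and the equivalence of Nikodym, restriction and local smoothing estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for operator-valued functions, the Nikodym maximal inequality in $\R^{d+1}$, the local smoothing estimate for the Schr\"odinger equation on $\R^d$ and the Fourier extension estimate for the paraboloid have comparable best constants. This holds at every exponent, at every scale and for every signature of the paraboloid. Thus in the noncommutative setting a Kakeya type inequality implies restriction without loss. We then establish the noncommutative analogue of Wolff's maximal theorem. It yields the full local smoothing gain on every quantum Euclidean space $\mathcal R_\theta^d$, $d\ge2$, for $p\ge 2(d+3)/(d+1)$, which is beyond the Stein--Tomas range.
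\end{abstract}
\maketitle

\section{Introduction}

In 1971, Fefferman \cite{Fe} used Besicovitch sets to disprove the disc multiplier conjecture. Since then the geometry of thin tubes has been tied to oscillatory estimates by a chain of implications. Sogge's local smoothing conjecture implies the Bochner--Riesz conjecture, which implies the restriction conjecture, which implies the Kakeya and Nikodym maximal conjectures; see \cite{Ta99}. Bourgain \cite{Bo} showed that Kakeya estimates give restriction estimates in return, but with a loss in the exponent. Two landmarks are Wolff's maximal theorem \cite{Wo}, proved by the hairbrush argument, and Tao's restriction theorem \cite{Ta03}. Recently the scalar conjecture at the top of the chain was proved in all dimensions by OpenAI \cite{OAI}; see \cite{XW} for an exposition. The chain does not reach the hyperbolic paraboloids.

The noncommutative theory is understood mainly in the plane. Lai \cite{Lai} proved a planar Kakeya type inequality and the sharp Bochner--Riesz theorem on two-dimensional quantum tori. Hong, Lai and Wang treated restriction \cite{HLW1}, and in \cite{HLW} they obtained half of the conjectured local smoothing gain for waves on the generalized Moyal planes. They also asked for noncommutative counterparts of the later scalar advances. The full gain in the plane was obtained by Lai and Liu \cite{LL}. In higher dimensions there are partial results, see e.g.\ \cite{LLLW}. To our knowledge there is no analogue of the theorems of Wolff and Tao, and no sharp estimate beyond the Stein--Tomas exponent. The argument of \cite{OAI} solves a Monge--Amp\`ere equation whose datum is the squared modulus of the wave, and it is not clear what this should mean for operators.

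In this paper, we show that for paraboloids the chain collapses in the noncommutative setting. The positive maximal inequality at the bottom is equivalent to the oscillatory estimates. We then prove that inequality in Wolff's range.

Let $h$ be a nondegenerate real quadratic form on $\R^d$, of any signature. Let $\mathcal R^d_\theta$ be the quantum Euclidean space associated with a real antisymmetric matrix $\theta$, and let $T_m$ be the Fourier multiplier with symbol $m$ (see Section \ref{S2}). For $x_0\in\mathcal S(\mathcal R_\theta^d)$ put $u(t)=T_{e^{ith}}x_0$. When $h(\xi)=|\xi|^2$, this is the solution of
\[
 i\partial_tu=\Delta_\theta u,\qquad u(0)=x_0 .
\]
The fixed time $L_p$ estimate costs $s_p=2d(\frac12-\frac1p)$ derivatives \cite{FHW}. Set
\[
 p_d=\frac{2(d+3)}{d+1},\qquad
 \kappa(p)=\begin{cases}(d+1)(\frac12-\frac1p),&2<p<p_d,\\[2pt] 2/p,&p_d\le p<\infty.\end{cases}
\]

\begin{theorem}\label{quantum}
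Let $d\ge2$, $2<p<\infty$ and $\kappa<\kappa(p)$. Then, uniformly in $\theta$,
\[
 \|u\|_{L_p(L_\infty([0,1])\overline\otimes\mathcal R^d_\theta)}\le C_{p,\kappa,h}\|x_0\|_{L_{p,s_p-\kappa}(\mathcal R^d_\theta)} .
\]
\end{theorem}

The gain $2/p$ cannot be exceeded even for $\theta=0$ \cite{Ro}, and $p_d$ is smaller than the Stein--Tomas exponent $2(d+2)/d$.

Theorem \ref{quantum} is deduced by transference from an operator-valued estimate. Let $(\M,\tau)$ be a semifinite von Neumann algebra and $\N_n=L_\infty(\R^n)\overline\otimes\M$. For $g\in L_p(\N_d)$ supported in the unit ball $B_1$, put
\[
 E_hg(x,t)=\int e^{i(x\cdot\xi+th(\xi))}g(\xi)\,d\xi .
\]
For $R\ge2$, let $\bS_{p,h}(R)$ and $\bE_{p,h}(R)$ be the least constants, valid for all $\M$, in
\begin{align*}
 \int_0^R\|e^{ith(D)}f\|_{L_p(\N_d)}^p\,dt&\le\bS_{p,h}(R)\|f\|_{L_p(\N_d)}^p\qquad(\operatorname{supp}\hat f\subset B_1),\\
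 \|1_{B_R}E_hg\|_{L_p(\N_{d+1})}^p&\le\bE_{p,h}(R)\|g\|_{L_p(\N_d)}^p .
\end{align*}

\begin{theorem}\label{opval}
Let $d\ge2$ and $p_d<p<\infty$. Then $\bS_{p,h}(R)\lesssim R^{d(p/2-1)}$, and
\[
 \|E_hg\|_{L_p(\N_{d+1})}\le C_{p,h}\|g\|_{L_p(\N_d)} .
\]
\end{theorem}

For $\M=\mathbb C$ and definite $h$, this is the range of Tao \cite{Ta03} and of Rogers and Seeger \cite{RS}. For indefinite $h$, the scalar extension estimate in this range is due to Lee \cite{Lee} and Vargas \cite{Va} when $d=2$, and to Barron \cite{Ba} when $h$ is not split. For split forms in $d\ge4$ variables, the results of \cite{Ba,HI} stop at the Stein--Tomas exponent. Our proof uses neither wave packets nor decoupling.

The reason behind Theorem \ref{opval} is the principal result of the paper. For $0<\delta\le\frac12$ and $|v|\le1$, consider the tube averages
\[
 \mathcal K_{\delta,v}F(x)=\frac1{|B_\delta|}\int_0^1\!\int_{B_\delta}F(x+tv+y,t)\,dy\,dt,\qquad x\in\R^d .
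\]
Let $\bN_r(\delta)$ be the least constant, valid for all $\M$ and all $F\ge0$, in the Nikodym maximal inequality
\[
 \Big\|{\sup_{|v|\le1}}^{+}\mathcal K_{\delta,v}F\Big\|_{L_r(\N_d)}\le\bN_r(\delta)\|F\|_{L_r(\N_{d+1})}.
\]

\begin{theorem}\label{equiv}
Let $d\ge1$, $2<p<\infty$ and $r=p/(p-2)$. For every nondegenerate $h$ and every $R\ge2$,
\[
 \bS_{p,h}(R)\approx R\,\bN_r(1/R)^{p/2}\approx R^{d(p/2-1)}\,\bE_{p,h}(R),
\]
with constants depending only on $d$, $p$ and $h$.
\end{theorem}

In particular, the noncommutative Nikodym conjecture $\bN_{d+1}(\delta)\lesssim_\varepsilon\delta^{-\varepsilon}$ is equivalent to the operator-valued restriction conjecture for any one paraboloid. It implies the classical restriction conjecture for all of them. The unconditional input is the following analogue of Wolff's theorem.

\begin{theorem}\label{wolff}
Let $d\ge2$ and $1<r<\frac{d+3}2$. Then $\bN_r(\delta)\lesssim\delta^{1-(d+1)/r}$.
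\end{theorem}

The power of $\delta$ is optimal, as the indicator function of a $\delta$-ball shows. Theorem \ref{equiv} also shows what a higher-dimensional version of \cite{LL} would have to contain.

\begin{corollary}\label{wave}
Let $n=d+1\ge2$ and $p=\frac{2n}{n-1}$. Suppose that for every $\varepsilon>0$, uniformly in $\M$,
\begin{equation}\label{LS}
 \|e^{it|D|}f\|_{L_p(L_\infty([1,2])\overline\otimes\N_n)}\le C_\varepsilon\|(1-\Delta)^{\varepsilon/2}f\|_{L_p(\N_n)} .
\end{equation}
Then $\bN_n(\delta)\lesssim_\varepsilon\delta^{-\varepsilon}$, and $\bE_{p,h}(R)\lesssim_\varepsilon R^\varepsilon$ for every nondegenerate $h$ on $\R^{n-1}$.
\end{corollary}

We do not prove \eqref{LS} for $n\ge3$, nor any new estimate for the wave equation or for spherical Bochner--Riesz means. For $d\ge2$, the range $2(d+1)/d<p\le p_d$ in Theorem \ref{opval} remains open.

Let us describe the two ideas. We first represent $f$ by an operator $A$ with kernel $\hat f(\xi-\eta)$, in the spirit of the Fourier--Schur transference of \cite{NR,CS}. Up to unitaries, the propagator multiplies this kernel by $e^{-it\nabla h(\xi)\cdot\eta}$. So it translates the row of $A$ indexed by $\xi$ with velocity $\nabla h(\xi)$. Now $A^*A$ is the sum of the squares of the rows, with no cross terms. It therefore evolves exactly as a sum of tubes with positive operator weights, and all the interference is stored in the noncommutativity of these weights.

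The second idea is a hairbrush argument for such weights. One can no longer select a stem through a point of high multiplicity. Instead we write a spectral projection $e$ of the multiplicity $\rho$ as $e=\rho\cdot\rho^{-1}e$, and expand the first factor as an integral over all stems. After the Cauchy--Schwarz inequality, each stem leads to a planar $L_2$ estimate for Hilbert space valued functions.

\begin{remark}
The scalar reverse square function estimate (see \cite{Te}) is not available here. Let $e_{jk}$, $1\le j,k\le N$, be matrix units, and put $f_{jk}=e_{jk}e^{i(jx_1+kx_2)/N+it(j^2+k^2)/N^2}$. These waves lie in distinct $N^{-1}$-caps of the paraboloid. Their sum has rank one and Schatten norm $N$ at every point, while the row and column square functions have norm $N^{1/2+1/p}$. So the estimate fails for every $p>2$ once $d\ge2$.
\end{remark}

The rest of the paper is arranged as follows.
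\begin{itemize}
\item Section \ref{S2} collects the preliminaries.
\item In Section \ref{S3} we prove Theorem \ref{equiv} and Corollary \ref{wave}, and reduce Theorems \ref{opval} and \ref{wolff} to Proposition \ref{key}.
\item Sections \ref{S4} and \ref{S5} contain the proof of Proposition \ref{key}.
\item Section \ref{S6} contains the proof of Theorem \ref{quantum}.
\item In Appendix \ref{AP}, the same mechanism gives a short proof of a restriction theorem over finite fields.
\end{itemize}

\textbf{Notation:} Implicit constants may depend on $d$, $h$ and the exponents, but never on $\M$, $R$ or $\delta$. We write $q=p/2$, so that $r$ is the conjugate index of $q$. The trace of $\N_n$ is denoted by $\varphi$. We put $D=-i\nabla$, $\omega_\delta=|B_\delta|^{-1}1_{B_\delta}$ and $\omega=\omega_1$.

\section{Preliminaries}\label{S2}

\subsection{Noncommutative $L_p$ spaces}
We refer to \cite{PX} for the following facts. The spaces $L_p(\M)$ satisfy H\"older's inequality and form a complex interpolation scale. One has $\|x\|_p^2=\|x^*x\|_{p/2}=\|xx^*\|_{p/2}$, and $\|x\|_q\le\|y\|_q$ if $0\le x\le y$. For the real method, if $1<p_0<p<\infty$ and $1/p=(1-\vartheta)/p_0$, then
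\begin{equation}\label{real}
 (L_{p_0,1},L_\infty)_{\vartheta,p}=(L_{p_0},L_\infty)_{\vartheta,p}=L_p ,
\end{equation}
with constants independent of $\M$. We identify $L_p(\N_n)$ with $L_p(\R^n;L_p(\M))$. Finite sums of tensors of Schwartz functions with bounded elements of finite trace support are dense in it, and are called test functions.

\subsection{Noncommutative $\ell_\infty$-valued $L_p$ spaces}
For a family $(x_v)$ of positive elements of $L_r$, the maximal norm is
\[
 \|{\sup_v}^+x_v\|_r=\inf\{\|a\|_r:x_v\le a\ \text{for all }v\}.
\]
It equals the supremum of $\sum_v\tau(x_vg_v)$ over all finite families $g_v\ge0$ with $\|\sum_vg_v\|_q\le1$; see \cite{Ju} and \cite[Section 2]{JX}. The adjoint of $\mathcal K_{\delta,v}$ sends $g$ to $(\omega_\delta*g)(x-tv)$, $0\le t\le1$. After rescaling, $\bK(R):=R\,\bN_r(1/R)^q$ is therefore the least constant in
\begin{equation}\label{dual}
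 \int_0^R\Big\|\sum_v(\omega*g_v)(\cdot-tv)\Big\|_q^q\,dt\le\bK(R)\Big\|\sum_vg_v\Big\|_q^q
\end{equation}
for finite families $g_v\ge0$ in $L_q(\N_d)$ with $|v|\le1$. The left side does not change when the same vector is added to all the velocities. By the triangle inequality, the unit ball of velocities can thus be replaced by any fixed ball or cube, at the cost of a constant.

\subsection{Quantum Euclidean spaces}
The algebra $\mathcal R^d_\theta$ is generated by a strongly continuous family of unitaries with $U_\theta(\xi)U_\theta(\eta)=e^{\frac i2(\eta,\theta\xi)}U_\theta(\xi+\eta)$. Its Schwartz class consists of the operators $U_\theta(f)=\int f(\xi)U_\theta(\xi)\,d\xi$ with $f\in\mathcal S(\R^d)$, and its trace is $\tau_\theta(U_\theta(f))=f(0)$. Multipliers are defined by $T_mU_\theta(f)=U_\theta(mf)$. The Laplacian $\Delta_\theta$ has symbol $-|\xi|^2$, and $\|x\|_{L_{p,s}}=\|T_{(1+|\xi|^2)^{s/2}}x\|_p$. The automorphisms $U_\theta(\xi)\mapsto e^{iy\cdot\xi}U_\theta(\xi)$, $y\in\R^d$, form a strongly continuous isometric group on $L_p(\mathcal R_\theta^d)$ for $p<\infty$ \cite[Section 6]{HLW}.

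We will use the Calder\'on--Coifman--Weiss transference principle in this form.

\begin{lemma}\label{transfer}
Let $(\beta_y)_{y\in\R^d}$ be a strongly continuous isometric group on $L_p(\M)$, and let $(K_t)_{0\le t\le R}$ be a continuous family in $\mathcal S(\R^d)$. If $\int_0^R\|K_t*f\|_p^p\,dt\le C\|f\|_p^p$ on $L_p(\N_d)$, then
\[
 \int_0^R\Big\|\int K_t(y)\beta_{-y}a\,dy\Big\|_p^p\,dt\le C\|a\|_p^p,\qquad a\in L_p(\M).
\]
\end{lemma}
\begin{proof}
Take $f(x)=1_{B_\Lambda}(x)\beta_xa$. Uniformly for $|x|\le\Lambda-\sqrt\Lambda$ and $t\in[0,R]$, we have $K_t*f(x)=\beta_x\int K_t(y)\beta_{-y}a\,dy+o(1)$ as $\Lambda\to\infty$. Divide by $|B_\Lambda|$ and pass to the limit.
\end{proof}

\section{Proof of the main theorems}\label{S3}

Modulating $f$ only translates and modulates $e^{ith(D)}f$. A partition of unity therefore gives, for every $\psi\in C_c^\infty(\R^d)$ and every $f\in L_p(\N_d)$,
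\begin{equation}\label{psi}
 \int_0^R\|\psi(D)e^{ith(D)}f\|_p^p\,dt\lesssim_\psi\bS_{p,h}(R)\|f\|_p^p .
\end{equation}

\subsection{Proof of Theorem \ref{equiv}}
Fix an even function $\chi\in C_c^\infty(B_2)$ with $\chi\ge0$, and $\chi>0$ on $\overline{B_1}$. Put $k=|(\chi^2)^\vee|^2$. Let $\mathcal B=B(L_2(\R^d))\overline\otimes\M$ with the trace $\operatorname{Tr}\otimes\tau$. Regard $f\in\N_d$ as a multiplication operator, and define
\[
 \Pi(f)=\chi(D)f\chi(D)\in\mathcal B .
\]
The next lemma is a Berezin--Lieb type inequality.

\begin{lemma}\label{BL}
For $1<p<\infty$ we have $\|k*f\|_p\lesssim\|\Pi(f)\|_p\lesssim\|f\|_p$. If $\operatorname{supp}\hat f\subset B_1$, then $\|\Pi(f)\|_p\approx\|f\|_p$.
\end{lemma}
\begin{proof}
The map $\Pi$ is positive, is bounded on $L_\infty$, and multiplies the trace by $(2\pi)^{-d}\|\chi\|_2^2$. So it is bounded on every $L_p$, and so is its adjoint $\Pi^*$. Computing the trace of $\chi^2(D)f\chi^2(D)g$ from the kernels gives $\Pi^*\Pi f=k*f$. This proves the first assertion. The function $\hat k=(2\pi)^{-d}\chi^2*\chi^2$ is smooth and positive near $\overline{B_1}$. Hence, if $\operatorname{supp}\hat f\subset B_1$, then $f$ is the convolution of $k*f$ with a fixed Schwartz function.
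\end{proof}

Let $\alpha_y(x)=e^{iy\cdot D}xe^{-iy\cdot D}$. This is a trace preserving action of $\R^d$ on $\mathcal B$, and $\alpha_y\Pi(f)=\Pi(f(\cdot+y))$. For a finite measure $\mu$ write $\alpha(\mu)=\int\alpha_y\,d\mu(y)$. We will use the identity
\begin{equation}\label{quad}
 h(\xi-\eta)=h(\xi)-\nabla h(\xi)\cdot\eta+h(\eta).
\end{equation}

\emph{Step 1: $\bS_{p,h}(R)\lesssim\bK(R)$.}
Let $f$ be a test function with $\operatorname{supp}\hat f\subset B_1$. In the Fourier representation of $L_2(\R^d)$, the operator $\Pi(f)$ has kernel
\[
 A(\xi,\eta)=(2\pi)^{-d}\chi(\xi)\hat f(\xi-\eta)\chi(\eta).
\]
By \eqref{quad}, $\Pi(e^{ith(D)}f)=e^{ith(D)}A_te^{ith(D)}$, where $A_t$ has kernel $A(\xi,\eta)e^{-it\nabla h(\xi)\cdot\eta}$. Let $\nu_\xi\in\mathcal B$ be the positive operator with kernel $(\eta,\eta')\mapsto A(\xi,\eta)^*A(\xi,\eta')$. It depends continuously on $\xi$ in $L_q(\mathcal B)$ and vanishes for $|\xi|\ge2$. Composing the kernels, we find
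\begin{equation}\label{identity}
 \rho_t:=A_t^*A_t=\int\alpha_{t\nabla h(\xi)}(\nu_\xi)\,d\xi .
\end{equation}
By Lemma \ref{BL}, $\|e^{ith(D)}f\|_p^p\approx\|\rho_t\|_q^q$ for all $t$.

Let $(b_v)$ be a finite family of positive elements of $L_q(\mathcal B)$, with $v$ in a fixed ball. Apply \eqref{dual}, with $\mathcal B$ as the coefficient algebra, to $g_v(x)=1_{B_\Lambda}(x)\alpha_{-x}(b_v)$. For $|x|\le\Lambda-CR$ we have $(\omega*g_v)(x-tv)=\alpha_{-x}\alpha(\omega)\alpha_{tv}(b_v)$. Dividing by $|B_\Lambda|$ and letting $\Lambda\to\infty$ gives
\[
 \int_0^R\Big\|\alpha(\omega)\sum_v\alpha_{tv}(b_v)\Big\|_q^q\,dt\lesssim\bK(R)\Big\|\sum_vb_v\Big\|_q^q .
\]
Applied to the Riemann sums of \eqref{identity}, this yields
\[
 \int_0^R\|\alpha(\omega)\rho_t\|_q^q\,dt\lesssim\bK(R)\|\rho_0\|_q^q .
\]

It remains to remove $\alpha(\omega)$. Choose a real Schwartz function $\phi$ with $\hat\phi=1$ on $B_4$, and a finite positive measure $\mu$ with $|\phi|\le\mu*\omega$. The kernel of $\rho_t$ is supported in $B_2\times B_2$, so $\rho_t=\alpha(\phi)\rho_t\le\alpha(\mu)\alpha(\omega)\rho_t$. Hence $\|\rho_t\|_q\lesssim\|\alpha(\omega)\rho_t\|_q$, and Step 1 follows.

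\emph{Step 2: $\bK(R)\lesssim\bS_{p,h}(R)$.}
Let $(g_v)$ be a finite family of bounded positive elements of $L_q(\N_d)$, with $|v|\le1$. Define $\xi_v$ by $\nabla h(\xi_v)=-v$. In a matrix algebra over $\mathcal B$, consider the column
\[
 A=\sum_ve_{v,1}\otimes g_v^{1/2}\chi(D)
\]
and the isometric group $\beta_y(x)=\big(\sum_ve^{iy\cdot\xi_v}e_{v,v}\big)\,x\,e^{-iy\cdot D}$. Take $\psi\in C_c^\infty$ equal to one on a fixed ball containing all the sets $\xi_v-B_2$, and let $K_t=(\psi e^{ith})^\vee$. Then
\[
 A_t:=\int K_t(y)\beta_{-y}A\,dy=\sum_ve_{v,1}\otimes g_v^{1/2}\chi(D)e^{ith(\xi_v-D)} .
\]
By \eqref{quad}, $A_t^*A_t$ is unitarily equivalent to $e_{1,1}\otimes\Pi(G_t)$, where $G_t=\sum_vg_v(\cdot-tv)$. Lemma \ref{BL}, Lemma \ref{transfer} and \eqref{psi} give
\[
 \int_0^R\|k*G_t\|_q^q\,dt\lesssim\int_0^R\|A_t\|_p^p\,dt\lesssim\bS_{p,h}(R)\|A\|_p^p\lesssim\bS_{p,h}(R)\|G_0\|_q^q .
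\]
Since $k\ge0$ is continuous and $k(0)>0$, the function $\omega$ is dominated by a finite sum of multiples of translates of $k$. This proves \eqref{dual} with the constant $C\bS_{p,h}(R)$.

\emph{Step 3: the extension operator.}
This is the classical argument of \cite{Ro,RS}, which is valid for functions with values in any Banach space. Write $h(\xi)=\frac12H\xi\cdot\xi$ and $\tilde h(\xi)=-\frac12H^{-1}\xi\cdot\xi$. By Steps 1 and 2, it suffices to compare $\bS_{p,h}$ with $\bE_{p,\tilde h}$. Multiplying $g$ by a unimodular function translates $E_{\tilde h}g$ by any desired vector. So in the definition of $\bE_{p,\tilde h}(T)$ we may replace $B_T$ by any set of diameter $O(T)$. Note also that $\bS_{p,h}\gtrsim1$ and $\bE_{p,\tilde h}\gtrsim1$.

If $g$ is supported in $B_1$ and $f=g(\cdot/T)$, the explicit kernel of $e^{ith(D)}$ gives
\begin{equation}\label{conf}
 \|e^{ith(D)}f(x)\|_{L_p(\M)}=c\,t^{-d/2}T^d\big\|E_{\tilde h}g\big(TH^{-1}x/t,\,T^2/t\big)\big\|_{L_p(\M)} .
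\end{equation}
For $T/2\le t\le T$, the change of variables in \eqref{conf} has Jacobian $\approx1$. Moreover $\|f\|_p^p=T^d\|g\|_p^p$.

First take $T=R$. If $\psi=1$ on a large ball, the kernel of $(1-\psi(D))e^{ith(D)}$ is $O(R^{-N})$ for $|x|\lesssim R$ and $R/2\le t\le R$, by nonstationary phase. Then \eqref{psi} and \eqref{conf} give $\bE_{p,\tilde h}(R)\lesssim R^{-d(q-1)}\bS_{p,h}(R)$.

Conversely, for $T/2\le t\le T$, the kernel of $\psi(D)e^{ith(D)}$ decays rapidly outside a ball of radius $CT$. To estimate this operator we may thus assume that $f$ is supported in $B_T$, and integrate over $|x|\lesssim T$ only. The convolution with $\check\psi$ is removed by Minkowski's inequality. By \eqref{conf}, the times $T/2\le t\le T$ contribute $O(T^{d(q-1)}\bE_{p,\tilde h}(T))$ to $\bS_{p,h}(R)$. The times $t\le1$ contribute $O(1)$. Summing over dyadic $T\le2R$ completes the proof. \qed

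\subsection{Proof of Corollary \ref{wave}}
Rescaling \eqref{LS} and summing over dyadic time intervals, we get
\[
 \int_0^T\|e^{it|D|}F\|_p^p\,dt\lesssim_\varepsilon T^{1+\varepsilon}\|F\|_p^p
\]
whenever $\hat F$ is supported in $\{\frac12\le|\xi|\le2\}$. Let $\operatorname{supp}\hat f\subset B_1\subset\R^d$, and let $\phi\ne0$ be a Schwartz function on $\R$ with spectrum in $[-1,1]$. Take $T=2R^2$ and $F(x,y)=f(x/\sqrt R)e^{iy}\phi(y/T)$. On the spectrum of $F$ we have $\xi=(\zeta/\sqrt R,1+\sigma/T)$ with $|\zeta|,|\sigma|\le1$, and
\[
 |\xi|=\xi_n+\frac{|\zeta|^2}{2R}+R^{-2}\Theta_R(\zeta,\sigma).
\]
All derivatives of $\Theta_R$ are bounded uniformly in $R$. For $t\le T$ the last term can thus be removed by a multiplier with uniformly integrable kernel. Substituting $s=t/(2R)$, we obtain $\bS_{p,|\cdot|^2}(R)\lesssim_\varepsilon R^{1+2\varepsilon}$. Here $d(q-1)=1$ and $r=n$, so Theorem \ref{equiv} gives both assertions. \qed

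\subsection{Proof of Theorems \ref{opval} and \ref{wolff}}
For $R\ge1$, let $\mathcal C_R$ be the class of Borel functions $\nu:\R^d\times[0,1]^d\to\M_+\cap L_1(\M)$, extended by zero, such that $|\nu|:=\iint\tau(\nu(a,v))\,da\,dv<\infty$ and
\begin{equation}\label{class}
 \int\nu(a,v)\,dv\le1,\qquad\int_L\nu(a,v)\,d\mathcal H^1(v)\le R^{d-1},\qquad\nu(a,v)\le R^d
\end{equation}
for all $a$, all $v$ and all lines $L\subset\R^d$. We think of $\nu(a,v)$ as the weight of the line $t\mapsto a+tv$. The multiplicity of $\nu$ is
\[
 \rho_\nu(x,t)=1_{[0,1]}(t)\int\nu(x-tv,v)\,dv .
\]

\begin{proposition}\label{key}
Let $d\ge2$ and $\frac{d+3}{d+1}<q<2$. For every $\nu\in\mathcal C_R$,
\[
 \varphi(\rho_\nu^q)\lesssim R^{d(q-1)-1}|\nu| .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{wolff}]
Let $(g_v)$ be a finite positive family. Put $g=\sum_vg_v$ and $G(x,t)=1_{[0,1]}(t)\sum_v(\omega_\delta*g_v)(x-tv)$. We must show that
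\begin{equation}\label{goal}
 \|G\|_q\lesssim\delta^{(d+1)/q-d}\|g\|_q,\qquad\tfrac{d+3}{d+1}<q<\infty .
\end{equation}
We may assume that $v\in[0,\frac12]^d$. Fix $q_0<\min(q,2)$ with $q_0>\frac{d+3}{d+1}$, and let $p_0=2q_0$.

Suppose first that $g\le1$. With $c=1+\sqrt d$, set
\[
 \nu(a,v')=\delta^{-d}\sum_v(\omega_{c\delta}*g_v)(a)\,1_{v+[0,\delta]^d}(v').
\]
Then $\nu/\sqrt d\in\mathcal C_{1/\delta}$, $|\nu|=\|g\|_1$ and $G\le c^d\rho_\nu$. By Proposition \ref{key} and homogeneity,
\begin{equation}\label{restricted}
 \|G\|_{q_0}^{q_0}\lesssim\delta^{1-d(q_0-1)}\|g\|_\infty^{q_0-1}\|g\|_1 .
\end{equation}
Also $G(x,t)\lesssim\delta^{-d}\int_{|y-x|\le C}g(y)\,dy$, so $\|G\|_\infty\lesssim\delta^{-d}\|g\|_\infty$.

To interpolate, we linearize. For a column $a=(a_v)$, let $\mathcal Ta(x,t)$ be the column indexed by $(v,y)$ with entries $1_{[0,1]}(t)\omega_\delta(y)^{1/2}a_v(x-tv-y)$. If $g_v=a_v^*a_v$, then $|a|^2=g$ and $|\mathcal Ta|^2=G$. Apply \eqref{restricted} to each piece $a1_{(2^j,2^{j+1}]}(|a|)$ and sum over $j\in\mathbb Z$. This gives
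\[
 \|\mathcal Ta\|_{p_0}\lesssim\delta^{(d+1)/p_0-d/2}\|a\|_{p_0,1},\qquad\|\mathcal Ta\|_\infty\lesssim\delta^{-d/2}\|a\|_\infty .
\]
Columns form complemented subspaces of noncommutative $L_p$ spaces, with a projection independent of $p$. So \eqref{real} gives $\|\mathcal Ta\|_p\lesssim\delta^{(d+1)/p-d/2}\|a\|_p$ for $p=2q$. This is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{opval}]
The condition $p>p_d$ means that $r<\frac{d+3}2$. Since $q/r=q-1$, Theorem \ref{wolff} gives $R\,\bN_r(1/R)^q\lesssim R^{d(q-1)}$. By Theorem \ref{equiv}, $\bS_{p,h}(R)\lesssim R^{d(q-1)}$ and $\bE_{p,h}(R)\lesssim1$. Let $R\to\infty$ in the last estimate.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{S4}

Let $\gamma(R)$ be the supremum of $R^{1-d(q-1)}\varphi(\rho_\nu^q)/|\nu|$ over all $\M$ and all nonzero $\nu\in\mathcal C_R$. Since $\rho_\nu\le R^d$ and $\varphi(\rho_\nu)=|\nu|$, we have $\gamma(R)\le R$. We must show that $\gamma$ is bounded.

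Let $K$ be a large integer, to be fixed later, and let $R\ge K$. Fix $\nu\in\mathcal C_R$ and normalize the trace so that $|\nu|=1$. Write $\rho=\rho_\nu$ and $\Phi=\varphi(\rho^q)$. Cut $[0,1]^d$ into cubes $Q_j$ of side $1/K$, and let $\rho_j$ be the multiplicity of $\nu1_{Q_j}(v)$. We write $j\sim l$ if the closures of $Q_j$ and $Q_l$ meet.

\subsection{Some lemmas}
The first lemma is an operator version of the bilinear reduction of \cite{TVV}.

\begin{lemma}\label{broad}
With a constant $C$ independent of $K$,
\[
 \Phi\le C\sum_j\varphi(\rho_j^q)+4K^{4d}\max_{j\not\sim l}\varphi(\rho_j^{q-1}\rho_l).
\]
\end{lemma}
\begin{proof}
Let $b$ be the row $(\rho_j^{1/2})_j$. Then $bb^*=\rho$, so the matrix $b^*b=(\rho_j^{1/2}\rho_l^{1/2})_{j,l}$ has norm $\Phi^{1/q}$ in $L_q$. Its entries with $j\sim l$ lie on $3^d$ diagonals. By H\"older's inequality, each of these diagonals has norm at most $(\sum_j\|\rho_j\|_q^q)^{1/q}$. Each of the other entries satisfies
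\[
 \|\rho_j^{1/2}\rho_l^{1/2}\|_q\le\|\rho_j^{1-q/2}\|_{\frac{2q}{2-q}}\|\rho_j^{(q-1)/2}\rho_l^{1/2}\|_2\le\Phi^{\frac1q-\frac12}\varphi(\rho_j^{q-1}\rho_l)^{1/2}.
\]
There are at most $K^{2d}$ of them. One of the two groups of entries has norm at least $\frac12\Phi^{1/q}$, and the lemma follows.
\end{proof}

The first term in Lemma \ref{broad} is handled by rescaling. If $Q_j=c_j+[0,1/K]^d$, then $K^{-d}\nu(a/K,c_j+v/K)$, $v\in[0,1]^d$, belongs to $\mathcal C_{R/K}$. Its multiplicity is $\rho_j(x/K+tc_j,t)$, and its mass is $K^d|\nu1_{Q_j}|$. Hence
\begin{equation}\label{narrow}
 \sum_j\varphi(\rho_j^q)\le\gamma(R/K)(R/K)^{d(q-1)-1}.
\end{equation}

For the second term, fix $j\not\sim l$. Let $\nu'=\nu1_{Q_j}$ be the stems and $\nu''=\nu1_{Q_l}$ the bristles, with multiplicities $\rho'=\rho_j$ and $\rho''=\rho_l$. For a function $W$ on $\R^{d+1}$ and an interval $J$, put
\[
 W_J(a,v)=\int_JW(a+tv,t)\,dt .
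\]
We write $1_J$ for the indicator function of $\R^d\times J$. The following hairbrush estimate is proved in Section \ref{S5}.

\begin{lemma}\label{brush}
Let $I,J\subset[0,1]$ be intervals of length $s\ge1/R$ with $s\le\operatorname{dist}(I,J)\le2s$. For $W\in L_2(\N_{d+1})$,
\begin{multline*}
 \int_I\iiint\big\|\nu''(x-tv,v)^{\frac12}\,W_J(x-tv,v)\,\nu'(x-tv_0,v_0)^{\frac12}\big\|_{L_2(\M)}^2\,dv\,dv_0\,dx\,dt\\
 \lesssim_K(R/s)^{d-1}\log^2(2+Rs)\,\|1_JW\|_2^2 .
\end{multline*}
\end{lemma}

\subsection{A level set estimate}
For $0<\lambda\le R^d$, let $e=1_{(\lambda,\infty)}(\rho')$ and $S(\lambda)=\varphi(e\rho'')$. Since $\rho'\le R^d$, the spectral theorem gives
\begin{equation}\label{layer}
 \varphi(\rho'^{\,q-1}\rho'')=(q-1)\int_0^{R^d}\lambda^{q-2}S(\lambda)\,d\lambda .
\end{equation}
From $\lambda^qe\le\rho'^{\,q}$, $\lambda^{q-1}e\le\rho'^{\,q-1}$ and H\"older's inequality,
\begin{equation}\label{cheb}
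 \varphi(e)\le\lambda^{-q}\Phi,\qquad\lambda^{-1}S(\lambda)\le\lambda^{-q}\Phi .
\end{equation}
Fix $\lambda$ and write $S=S(\lambda)$. Let $Y=e_{[0,1]}$, so that $S=\iint\tau(\nu''Y)\,da\,dv\le1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
 S^2\le\iint\tau(\nu''Y^2)\,da\,dv .
\end{equation}

Let $s\in[1/R,1]$ be dyadic. We tile $[0,1]^2$ by two kinds of dyadic squares $I\times J$. The near squares have side $s$, with $I$ and $J$ equal or adjacent. The far squares have side $s'\ge s$, with $I$ and $J$ neither equal nor adjacent, but with adjacent parents. Accordingly $Y^2=\sum e_Je_I$.

Since $0\le e_I\le s$ for $|I|=s$, the near squares satisfy
\[
 e_Je_I+e_Ie_J\le e_I^2+e_J^2\le s(e_I+e_J).
\]
Their total contribution to \eqref{CS} is at most $3sS$.

For a far square of side $s'$, we have
\[
 \Lambda_{I,J}:=\iint\tau(\nu''e_Je_I)\,da\,dv=\int_I\iint\tau\big((\nu''e_J)(x-tv,v)\,e(x,t)\big)\,dv\,dx\,dt .
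\]
Let $\tilde e=\rho'^{-1}e$, defined by functional calculus. We insert the stems by writing
\[
 e(x,t)=\int\nu'(x-tv_0,v_0)\,\tilde e(x,t)\,dv_0 .
\]
The integrand becomes $\tau\big((\nu''^{1/2}e_J\nu'^{1/2})(\nu'^{1/2}\tilde e\nu''^{1/2})\big)$. We apply the Cauchy--Schwarz inequality in all the variables. The first factor is estimated by Lemma \ref{brush}. Since $\tilde e\rho'\tilde e=\tilde e\le\lambda^{-1}e$, the square of the second factor is
\[
 \varphi(1_I\tilde e\rho'\tilde e\rho'')\le\lambda^{-1}\varphi(1_Ie\rho'').
\]
Therefore
\[
 |\Lambda_{I,J}|\lesssim_K(R/s')^{\frac{d-1}2}\log(2+Rs')\,\varphi(1_Je)^{\frac12}\big(\lambda^{-1}\varphi(1_Ie\rho'')\big)^{\frac12}.
\]

Choose $0<\sigma<\frac{d-1}2$ with $q>\frac{2+\sigma}{1+\sigma}$. This is possible because $q>\frac{d+3}{d+1}$. Each interval occurs in boundedly many far squares. We sum over the far squares of side $s'$ using \eqref{cheb}, and then over $s'\ge s$. This gives
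\begin{equation}\label{main}
 S^2\le3sS+C_KR^{d-1}(Rs)^{-\sigma}\lambda^{-q}\Phi .
\end{equation}

If $S\ge12/R$, choose $s\in(S/12,S/6]$. Then \eqref{main} gives $S^{2+\sigma}\lesssim_KR^{d-1-\sigma}\lambda^{-q}\Phi$. Write $\lambda=R^d\mu$ and recall that $\Phi\le\gamma(R)R^{d(q-1)-1}$. Whether or not $S\ge12/R$, we obtain
\[
 S(R^d\mu)\lesssim_KR^{-1}\Big(1+\big(\gamma(R)\mu^{-q}\big)^{\frac1{2+\sigma}}\Big),\qquad0<\mu\le1 .
\]
By the choice of $\sigma$ we have $q-1>\frac q{2+\sigma}$. So the integral \eqref{layer} converges at zero, and
\[
 \varphi(\rho'^{\,q-1}\rho'')\lesssim_KR^{d(q-1)-1}\big(1+\gamma(R)^{1/2}\big).
\]

Together with Lemma \ref{broad} and \eqref{narrow}, this shows that for $R\ge K$,
\[
 \gamma(R)\le CK^{1-d(q-1)}\gamma(R/K)+C_K\big(1+\gamma(R)^{1/2}\big).
\]
Since $d(q-1)>\frac{2d}{d+1}>1$, we can fix $K$ with $CK^{1-d(q-1)}\le\frac12$. Recall that $\gamma(R)\le K$ for $R\le K$. The finite number $\Gamma=\sup_{1\le R\le R_0}\gamma(R)$ thus satisfies $\Gamma\le\frac12\Gamma+K+C_K(1+\Gamma^{1/2})$. Hence it is bounded independently of $R_0$. \qed

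\section{Proof of Lemma \ref{brush}}\label{S5}

\subsection{A planar estimate}
We need a form of C\'ordoba's planar inequality with operator weights. As in \cite{MSS,HLW}, it is obtained from a Sobolev embedding in the direction variable.

\begin{lemma}\label{planar}
Let $\mathcal H$ be a Hilbert space, and let $c,R\ge1$ and $A>0$. Let $\mu:\R\times[0,c]\to B(\mathcal H)_+$ be measurable, with $\mu\le AR$ and $\int_0^c\mu(y,w)\,dw\le A$ for all $y$. Let $J\subset[0,1]$ be an interval of length $s\ge1/R$. For $V\in L_2(\R\times J;\mathcal H)$, put $XV(y,w)=\int_JV(y+tw,t)\,dt$. Then
\[
 \|XV\|_\mu^2:=\int_\R\int_0^c\|\mu^{1/2}XV\|_{\mathcal H}^2\,dw\,dy\lesssim_cA\log^2(2+Rs)\|V\|_2^2 .
\]
\end{lemma}
\begin{proof}
Write $V=\sum_{j\ge0}V_j$ by sharp cutoffs in the frequency $\eta$ dual to $y$. Here $|\eta|\le1$ for $j=0$, and $2^{j-1}<|\eta|\le2^j$ for $j\ge1$. The Fourier transform of $XV_j$ in $y$ is $\int_Je^{itw\eta}\hat V_j(\eta,t)\,dt$. We estimate it either by the Cauchy--Schwarz inequality in $t$, or, if $j\ge1$, by Plancherel's theorem in $w$. Since $\partial_wXV_j=X(t\partial_yV_j)$, we find
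\begin{equation}\label{avg}
 \|XV_j\|^2+4^{-j}\|\partial_wXV_j\|^2\lesssim_c\min(s,2^{-j})\|V\|_2^2 ,
\end{equation}
where the norms on the left are taken in $L_2(\R\times[0,c+1];\mathcal H)$.

For $u\in H^1([0,c+1];\mathcal H)$, $L\ge1$ and $w\in[0,c]$, we have
\[
 u(w)=\int_w^{w+1/L}\Big(Lu(z)-\big(1-L(z-w)\big)u'(z)\Big)dz .
\]
Apply $\mu(y,w)^{1/2}$, use the Cauchy--Schwarz inequality, and enlarge the domain of integration. This gives
\[
 \|\mu(y,w)^{\frac12}u(w)\|^2\le2\int_0^{c+1}\Big(L\langle\mu(y,w)u(z),u(z)\rangle+L^{-1}\langle\mu(y,w)u'(z),u'(z)\rangle\Big)dz .
\]
The vectors on the right do not depend on $w$. We can therefore integrate in $w$ and use $\int\mu\,dw\le A$. Take $u=XV_j(y,\cdot)$ and $L=2^j$, and integrate in $y$. By \eqref{avg},
\[
 \|XV_j\|_\mu^2\lesssim_cA\,2^j\min(s,2^{-j})\|V\|_2^2 .
\]
The bound $\mu\le AR$ gives the same estimate with $R$ in place of the factor $2^j$. Finally,
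\[
 \sum_{j\ge0}\big(\min(2^j,R)\min(s,2^{-j})\big)^{1/2}\lesssim\log(2+Rs).\qedhere
\]
\end{proof}

\subsection{The hairbrush}
In the integral of Lemma \ref{brush}, substitute $a_0=x-tv_0$. Fix the stem $(a_0,v_0)$ and put $b=\nu'(a_0,v_0)^{1/2}$. Use polar coordinates $v=v_0+w\zeta$ with $\zeta\in S^{d-1}$. Since $j\not\sim l$, only the values $1/K\le w\le\sqrt d$ occur.

The bristle that meets the stem at time $t$ starts from $a_0+y\zeta$, where $y=-tw$. At time $t'\in J$ it is at
\[
 a_0+t'v_0+(y+t'w)\zeta .
\]
For $t\in I$, the number $y+t'w=(t'-t)w$ belongs to $Z=\{z\in\R:s/K\le|z|\le4\sqrt d\,s\}$. Moreover
\[
 dv\,dt=w^{d-1}\,dw\,dt\,d\zeta=w^{d-2}\,dw\,dy\,d\zeta ,
\]
and $w^{d-2}\lesssim1$ because $d\ge2$.

For fixed $\zeta$, we apply Lemma \ref{planar} with $\mathcal H=L_2(\M)$, $c=\sqrt d$ and
\[
 \mu(y,w)=\nu''(a_0+y\zeta,v_0+w\zeta),\qquad V(z,t')=1_Z(z)\,W(a_0+t'v_0+z\zeta,t')\,b .
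\]
Here $\mu$ acts by left multiplication. By \eqref{class}, the hypotheses hold with $A=R^{d-1}$. Now integrate in $\zeta$ and return to Cartesian coordinates, which costs a factor $O_K(s^{1-d})$ on $Z$. The contribution of the stem $(a_0,v_0)$ is then at most
\[
 C_K(R/s)^{d-1}\log^2(2+Rs)\int_J\int_{|x'-a_0-t'v_0|\le Cs}\tau\big(W(x',t')\,\nu'(a_0,v_0)\,W(x',t')^*\big)\,dx'\,dt' .
\]
It remains to integrate over the stems. For fixed $(x',t')$, only stems with $|a_0-x'|\le C'$ contribute. By the first condition in \eqref{class},
\[
 \int_{|a_0-x'|\le C'}\int\nu'(a_0,v_0)\,dv_0\,da_0\lesssim1
\]
as an operator inequality. This proves Lemma \ref{brush}. \qed

\section{Proof of Theorem \ref{quantum}}\label{S6}

Let $\psi\in C_c^\infty(\R^d)$ and $j\ge0$. Rescale \eqref{psi} with $R\approx4^j$ and apply Theorem \ref{opval}. For $p>p_d$ this gives
\begin{equation}\label{dyadic}
 \Big(\int_0^1\|\psi(2^{-j}D)e^{ith(D)}f\|_p^p\,dt\Big)^{1/p}\lesssim2^{j(s_p-2/p)}\|f\|_p .
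\end{equation}
For $p=2$ the same operator is bounded uniformly in $j$, by Plancherel's theorem. Note that $s_{p_d}-2/p_d=(d-1)(\frac12-\frac1{p_d})$. Interpolating between $p=2$ and exponents slightly larger than $p_d$, we see that for all $2<p<\infty$ and $\varepsilon>0$, the estimate \eqref{dyadic} holds with the factor $2^{j(s_p-\kappa(p)+\varepsilon)}$.

Apply Lemma \ref{transfer} with $\M=\mathcal R^d_\theta$, the translation group of Section \ref{S2}, and $K_t=(\psi(2^{-j}\cdot)e^{ith})^\vee$. We obtain
\[
 \Big(\int_0^1\|T_{\psi(2^{-j}\cdot)e^{ith}}x\|_p^p\,dt\Big)^{1/p}\lesssim2^{j(s_p-\kappa(p)+\varepsilon)}\|x\|_p,\qquad x\in L_p(\mathcal R_\theta^d).
\]
Let $x_0=\sum_{j\ge0}x_{0,j}$ be an inhomogeneous Littlewood--Paley decomposition, and choose $\psi$ so that $\psi(2^{-j}\cdot)=1$ on the spectrum of $x_{0,j}$. With $s=s_p-\kappa$, the element $x_{0,j}$ is obtained from $T_{(1+|\xi|^2)^{s/2}}x_0$ by a multiplier whose kernel has $L_1$ norm $O(2^{-js})$. Hence $\|x_{0,j}\|_p\lesssim2^{-js}\|x_0\|_{L_{p,s}}$. Taking $\varepsilon<\kappa(p)-\kappa$ and summing over $j$ proves the theorem. \qed

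\appendix
\section{A restriction estimate over finite fields}\label{AP}

Over a finite field, and for scalar functions, the combination of \eqref{identity} with the hairbrush can be written without operators. Let $\mathbb F$ be a field of odd cardinality $k$, let $\mathrm e$ be a nontrivial additive character, and let $h$ be a nondegenerate quadratic form on $\mathbb F^d$. Put $P(\xi)=(\xi,h(\xi))$ and $Eg(z)=k^{-d}\sum_\xi g(\xi)\mathrm e(z\cdot P(\xi))$ for $z=(x,t)\in\mathbb F^{d+1}$.

\begin{theorem}
For $p_d<p<\infty$ we have $\sum_z|Eg(z)|^p\lesssim k^{-d}\sum_\xi|g(\xi)|^p$, uniformly in $\mathbb F$ and $h$.
\end{theorem}

For $d=2$ the exponent is $10/3$. It may be compared with $18/5$ in \cite{MT,Le} and $32/9$ in \cite{RSh}, although those results allow larger classes of data.

\begin{proof}
Let $|g|\le1$, $m=k^{-d}\sum|g|^2\le1$, $u=Eg$ and $w=|u|^2$. Put $\hat w(a)=\sum_zw(z)\mathrm e(-z\cdot a)$. Then
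\[
 \hat w(a)=k^{1-d}\sum_{P(\xi)-P(\xi')=a}g(\xi)\overline{g(\xi')}.
\]
So for $a=(\zeta,\sigma)$ we have $|\hat w(a)|\le1$ if $\zeta\ne0$, and $\hat w(0,\sigma)=km1_{\sigma=0}$. The operator $EE^*$ is the convolution with $\delta_0+K_0$, where $K_0$ has multiplier $k1_P-1$. Here $1_P$ is the indicator function of the graph of $h$. Define $\mathcal AV=\bar u\cdot(K_0*(uV))$.

We claim that if $\sum_xV(x,t)=0$ for each $t$, then
\begin{equation}\label{ff}
 \|\mathcal AV\|_2^2\le3k^{1-d}\|V\|_2^2 .
\end{equation}
Expand the inner factor $u$ as an average over $\eta\in\mathbb F^d$ and apply the Cauchy--Schwarz inequality in $\eta$. This gives
\[
 \|\mathcal AV\|_2^2\le k^{-2d-2}\sum_{a,a'}\hat V(a)\overline{\hat V(a')}\,C(a,a')\,\hat w(a'-a),
\]
where $C(a,a')=k^{-d}\sum_\eta\mu_\eta(a)\mu_\eta(a')$ and $\mu_\eta(a)=k1_P(a+P(\eta))-1$. Only points $a=(\zeta,\sigma)$, $a'=(\zeta',\sigma')$ with $\zeta,\zeta'\ne0$ occur.

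The condition $1_P(a+P(\eta))=1$ defines an affine hyperplane in $\eta$. Two nonparallel hyperplanes are independent events, so $C(a,a')=0$ unless $\zeta'$ is a multiple of $\zeta$. For each such $\zeta'$, the value of $C(a,a')$ is $k-1$ for one $\sigma'$ and $-1$ for the others. Hence $\sum_{a'}|C(a,a')\hat w(a'-a)|\le k^2+2k^2$. Schur's test and Plancherel's theorem give \eqref{ff}.

For $0<\lambda\le1$, let $\Omega=\{|u|>\lambda\}$ and $\Sigma=\sum_\Omega w\le km$. By duality,
\[
 \Sigma^2\le m\big(\Sigma+\langle\mathcal A1_\Omega,1_\Omega\rangle\big).
\]
Write $1_\Omega=V_0+V$, where $V_0(t)$ is the mean of $1_\Omega(\cdot,t)$. Then $K_0*(uV_0)=u\sum_{t'\ne t}V_0(t')$, so $V_0$ contributes at most $k^{-d}|\Omega|\Sigma\le k^{1-d}|\Omega|$. With \eqref{ff}, this gives $\Sigma^2\le m(\Sigma+3k^{(1-d)/2}|\Omega|)$. Since $\lambda^2|\Omega|\le\Sigma$,
\[
 \lambda^2|\Omega|\le m\min\big(k,\,1+3k^{\frac{1-d}2}\lambda^{-2}\big)\le4m\lambda^{-\frac4{d+1}} .
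\]
Thus $E$ is of restricted weak type $(p_d,p_d)$. Real interpolation with the trivial bound for $p=\infty$ completes the proof.
\end{proof}

\end{document}
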